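\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\smallskip\noindent}

\begin{document}
\title{Products of trees detect Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$-dimensional CAT(0) piecewise Euclidean complex with a geometric group action. We show that the product of $n$ copies of the $3$-regular tree embeds coarsely in $X$ if and only if $X$ contains a convex thick Euclidean building of dimension $n$, possibly reducible. This is a converse to a theorem of Bensaid--Nguyen. It implies that, among such complexes, containing such a building is a quasi-isometry invariant. We deduce it from a rigidity theorem for invariant measures on the space of $n$-flats of $X$.
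\end{abstract}
\maketitle

\section{Introduction}

Which coarse subspaces of a non-positively curved space come from convex ones? For Euclidean spaces the answer is classical. By Anderson--Schroeder \cite{AS} and Kleiner \cite{Kl}, a proper cocompact CAT(0) space that contains a quasi-isometric copy of $\RR^n$ contains an $n$-flat. For products of trees the obvious analogue is false. Let $T_3$ be the $3$-regular tree. Extending work of Fisher--Whyte \cite{FW}, Bensaid--Nguyen \cite{BN} proved that $T_3^n$ has a bi-Lipschitz embedding in every thick $n$-dimensional Euclidean building with cocompact affine Weyl group. Yet a building of type $\tilde A_2$ contains no convex product of two branching trees. This raises the converse question: can a top-dimensional product of trees occur for any reason other than the presence of a building?

\medskip\noindent
Bensaid \cite{Be} showed that $T_3^n$ does not embed coarsely in a proper cocompact CAT(0) space of rank less than $n$. Hagen--Sisto \cite{HS} studied coarse embeddings of $T_3^n$ in hierarchically hyperbolic spaces, and Bader--Bensaid--Petyt \cite{BBP} proved rigidity results for quasi-isometric embeddings of CAT(0) cube complexes. These last two works use structures in which products are given from the start. On the other side, buildings have been characterized by Ballmann--Brin \cite{BB}, Leeb \cite{Le}, Charney--Lytchak \cite{CL} and Stadler \cite{St}. Their hypotheses bear on all geodesics, on all links or on the whole boundary, and they recognize the entire space. We have to find a building inside a complex about which nothing else is known.

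\medskip\noindent
A \emph{model building} is a finite product of factors of two kinds: irreducible thick Euclidean buildings of dimension at least $2$ with discrete cocompact affine Weyl group, and trees whose vertices have valence at least $3$ and whose edge lengths lie between two positive constants.

\begin{thm}\label{main}
Let $X$ be a CAT(0) piecewise Euclidean complex of dimension $n\geq2$ on which a discrete group $\Gamma$ acts properly and cocompactly by cellular isometries. For $1\leq k\leq n$, the following are equivalent.
\begin{itemize}
\item[(1)] There is a coarse embedding $T_3^k\times\RR^{n-k}\to X$.
\item[(2)] There is a bi-Lipschitz embedding $T_3^k\times\RR^{n-k}\to X$.
\item[(3)] $X$ has a convex subset isometric to $B\times\RR^{n-j}$, where $B$ is a model building of dimension $j\geq k$.
\end{itemize}
\end{thm}

\noindent
The implication (3)$\Rightarrow$(2) comes from \cite{BN}; the new part is (1)$\Rightarrow$(3). Condition (1) is coarse and condition (3) is not, so we get the following.

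\begin{cor}
Let $X$ and $X'$ be two $n$-dimensional complexes as in Theorem \ref{main}, and suppose that $X$ embeds coarsely in $X'$. If $X$ contains a convex model building of dimension $n$, then so does $X'$. In particular, this property is a quasi-isometry invariant among these complexes.
\end{cor}

\noindent
For example, if $\Gamma$ contains a uniform lattice of an $n$-dimensional model building, then $X$ contains a convex model building of dimension $n$. The lattice may be distorted in $\Gamma$, and its building need not be a Bruhat--Tits building. Looking at a product of special vertices in the factors of $B$, we also obtain a local obstruction to coarse embeddings.

\begin{cor}
If $T_3^n$ embeds coarsely in $X$, then the link of some vertex of $X$ contains a convex thick spherical building of dimension $n-1$.
\end{cor}

\noindent
Consider the triangle complexes of rank $\frac74$ of Barr\'e--Pichot \cite{BP}. Their vertex links are M\"obius--Kantor graphs, which are connected and trivalent and are not generalized polygons. So these complexes contain no coarse copy of $T_3\times T_3$.

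\begin{rem}
It is not enough for the isometry group of $X$ to be cocompact. Orient $T_3$ towards an end, and turn each square of $T_3\times T_3$ into a rhombus with angle $2\pi/3$ at its source and at its sink. Every vertex link is then a complete bipartite graph $K_{3,3}$ with edges of lengths $\pi/3$ and $2\pi/3$, and with no cycle shorter than $2\pi$. This complex is CAT(0), has a cocompact isometry group, and satisfies (2) but not (3) for $k=2$. We also use throughout that $n$ is the dimension of $X$. Spaces whose dimension exceeds their rank, such as symmetric spaces, are not treated here.
\end{rem}

\subsection*{Main result}
From now on $X$ and $\Gamma$ are as in Theorem \ref{main}. A \emph{flat} is a subset of $X$ isometric to $\RR^n$. Let $\cF$ be the locally compact space of all flats. Theorem \ref{main} will follow from the next result.

\begin{thm}\label{rigidity}
Let $\mu$ be a $\Gamma$-invariant Radon measure on $\cF$. There is a $\mu$-conull set $\cG\subset\cF$ with the following property. Let $F_0\in\cG$. For almost every direction $v$ in $F_0$, let $Y$ be the union of all $F\in\cG$ such that $F\cap F_0$ contains a translate of an open cone around $-v$. Then $Y$ is convex in $X$ and is a Euclidean building.
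\end{thm}

\noindent
The building $Y$ need not be thick, and it may be a single flat. The theorem is a geometric counterpart of the high entropy theorem of Einsiedler--Katok \cite{EK} on diagonal actions on homogeneous spaces. In their setting the root system and the commutator relations are given. Here the root system is part of the conclusion.

\subsection*{About the proof}
Given a half-space of a random flat, there is a conditional law for the way the flat continues across the boundary. We first show that a single geodesic ray determines this law. This plays the role of the product structure in \cite{EK}. The proof estimates the entropy of convex sets, in the spirit of Milnor \cite{Mi}. Since a segment carries the same information in both directions, it follows that the normals of the branching walls, weighted by entropy, add up to zero.

Next, uniqueness of geodesics in the link of a codimension $2$ cell gives an entropy inequality. The vanishing of the weighted sum forces this inequality to be an equality. In the equality case the branching is invariant under the reflections in the walls, and a count shows that the links of $Y$ are generalized polygons.

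Finally, a coarse embedding of a product of trees provides a measure $\mu$, by averaging over an amenable group.

\subsection*{Organisation of the paper}
Section \ref{s:back} collects facts on flats and defines the branching laws. Section \ref{s:entropy} contains the entropy estimates. We prove Theorem \ref{rigidity} in Section \ref{s:proof} and Theorem \ref{main} in Section \ref{s:trees}.

\section{Background and preliminary results}\label{s:back}

\subsection{Background}
A map $f$ is a \emph{coarse embedding} if
\[
\rho_-(d(x,y))\leq d(f(x),f(y))\leq\rho_+(d(x,y))
\]
for some increasing functions $\rho_\pm$ tending to infinity. We refer to \cite{BH} for CAT(0) complexes. Cells are convex polytopes, and $X$ is locally finite with finitely many shapes. We call the cells of dimension $n$, $n-1$ and $n-2$ \emph{tiles}, \emph{facets} and \emph{ridges}. Links are CAT(1). In particular the link of a ridge is a metric graph with no cycle shorter than $2\pi$, so two of its points are joined by at most one immersed path of length less than $\pi$.

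Euclidean buildings are meant in the metric sense of \cite{KL,CL}. We use the following two results.

\begin{thm}[{\cite[Theorem 1.1]{CL}}]\label{CL}
Let $L$ be a connected CAT(1) piecewise spherical (resp.\ CAT(0) piecewise Euclidean) complex of dimension $j\geq2$. Suppose that every $(j-1)$-cell lies in at least two $j$-cells, that links of dimension at least $1$ are connected, and that links of dimension $1$ have diameter $\pi$. Then $L$ is isometric to a spherical (resp.\ Euclidean) building.
\end{thm}

\begin{thm}[{\cite[Sect.\ 4]{KL}, \cite[Sect.\ 5]{CL}}]\label{KL}
A locally finite piecewise Euclidean complex that is a Euclidean building is a product of a Euclidean space and of factors of three kinds: trees, cones over spherical buildings, and irreducible thick buildings of dimension at least $2$ with discrete cocompact affine Weyl group.
\end{thm}

\noindent
We write $H$ for Shannon entropy. Recall that $H(U,V)\leq H(U)+H(V)$, with equality if and only if $U$ and $V$ are independent. Also $H(U)\leq\EE[-\log q(U)]$ for every sub-probability vector $q$.

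\subsection{Flats}
By invariance of domain, every flat is a union of tiles. A \emph{wall} of a flat is a hyperplane of it that lies in the $(n-1)$-skeleton. The intersection of two flats is convex. If they share a tile, then an isometric chart on one of them extends to a chart on the other, and the two charts agree on the whole intersection. We use these charts to compare positions and directions in the two flats. A \emph{side} of a convex set is a face of codimension $1$.

\begin{lem}\label{flats}
There is $M$, depending only on $X$, such that the following hold in every flat $F$.
\begin{itemize}
\item[(1)] The walls have at most $M$ directions, and distinct parallel walls are at distance at least $1/M$.
\item[(2)] A convex union of tiles has at most $M$ sides.
\item[(3)] If another flat contains a half-space of $F$ and a point of $F$ outside it, then it contains a neighbourhood in $F$ of the boundary of the half-space.
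\end{itemize}
\end{lem}

\begin{proof}
(1) Two non-parallel walls meet along ridges, so their angles are sums of dihedral angles of tiles. The slab between two parallel walls contains a tile.

(2) The minimal faces of such a set are translates of one linear subspace. Its tangent cones along them belong to a finite list up to isometry. So the corresponding normal cones have solid angle bounded below in the orthogonal complement of that subspace. They have disjoint interiors, so there are boundedly many minimal faces. Each side contains one of them, and each of them lies in boundedly many sides.

(3) This follows from the convexity of the intersection.
\end{proof}

\subsection{Branching laws}
Fix a non-zero $\Gamma$-invariant Radon measure $\mu$ on $\cF$. For $K\subset X$, we write $\mu(K)$ for the measure of the set of flats that contain $K$. The flats containing a given tile form a compact open subset of $\cF$.

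A \emph{door} is a pair $\eps=(\sigma,e)$, where $\sigma$ is a tile and $e$ is a facet of $\sigma$. It is a door of $F$ if $\sigma\subset F$. In that case, let $F(\eps)$ be the other tile of $F$ containing $e$. Let $F^\eps$ be the half-space of $F$ that contains $\sigma$ and has $e$ in its boundary. The \emph{normal} of $\eps$ is the unit vector pointing out of $F^\eps$.

Restrict $\mu$ to the flats containing $\sigma$. The \emph{branching law} $q_F^\eps$ is the conditional law of $F(\eps)$ given $F^\eps$. For large $R$, let $q_{F,R}^\eps$ be the conditional law of $F(\eps)$ given only the half-ball of radius $R$ in $F^\eps$ centred at the barycentre of $e$. These laws can be chosen $\Gamma$-equivariantly.

\begin{lem}\label{laws}
For almost every $F$ and all doors $\eps$, $\eps'$ of $F$:
\begin{itemize}
\item[(1)] $q_F^\eps(F(\eps))>0$, and $q_{F,R}^\eps\to q_F^\eps$ as $R\to\infty$.
\item[(2)] If $\partial F^\eps$ is not a wall, then $q_F^\eps$ is a Dirac mass.
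\item[(3)] If $F^\eps=F^{\eps'}$, then for the flats $F'$ containing this half-space the tiles $F'(\eps)$ and $F'(\eps')$ determine each other. This bijection sends $q_F^\eps$ to $q_F^{\eps'}$.
\end{itemize}
\end{lem}

\begin{proof}
(1) is martingale convergence. In (2), some tile of $F$ straddles $\partial F^\eps$. Every flat containing $F^\eps$ contains this tile, hence contains $F(\eps)$ by Lemma \ref{flats}(3). The first assertion of (3) also follows from Lemma \ref{flats}(3). The second holds because both laws come from conditioning on the same half-space.
\end{proof}

\noindent
So a wall with a choice of normal has three invariants, which can be computed at any of its doors:
\[
d=\#\operatorname{supp}q_F^\eps,\qquad \eta=H(q_F^\eps),\qquad i=-\log q_F^\eps(F(\eps)).
\]
We call them its \emph{degree}, \emph{entropy} and \emph{information}. For a hyperplane that is not a wall we put $d=1$ and $\eta=i=0$. A wall with a normal is \emph{branching} if $d\geq2$, that is, if $\eta>0$. A priori these notions depend on the choice of normal.

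A facet lies in boundedly many tiles. Therefore the functions $-\log p(F(\eps))$, where $p$ is any conditional law of $F(\eps)$, are uniformly bounded in $L^2$. For such functions, almost everywhere convergence implies convergence in $L^1$.

Let $\Phi=\Phi(F)$ be the finite set of normals of branching walls. Choosing a chart on $F$ according to Haar measure, we get a finite measure on the space of parametrized flats modulo $\Gamma$. It is invariant under the translations of $\RR^n$. On almost every ergodic component $\Phi$ is constant. By the ergodic theorem, for each $\gamma\in\Phi$ there is then a number $s_\gamma>0$ such that
\begin{equation}\label{density}
\sum_{W}\eta(W)=s_\gamma t+o(t)\qquad(t\to\infty).
\end{equation}
The sum is over the walls with normal $\gamma$ that cross a segment of length $t$ issued from a fixed point in direction $\gamma$ or $-\gamma$. Put $s_\gamma=0$ for $\gamma\notin\Phi$.

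\section{Entropy along geodesics}\label{s:entropy}

Consider the pairs $(F,c)$, where $c$ is a unit speed line in the flat $F$. The product of $\mu$, Lebesgue measure and the uniform measure on directions gives a finite measure on these pairs modulo $\Gamma$. We normalize it and write $\EE$ for the expectation. It is invariant under shifting and reversing $c$. Almost surely $c$ avoids the ridges and is transverse to the facets.

Suppose that $c$ goes through the door $\eps=(\sigma,e)$ at time $t_0$, leaving $\sigma$. For $s>0$ and a tile $\sigma'\neq\sigma$ containing $e$, put
\[
p_s(\sigma')=\frac{\mu(c[t_0-s,t_0]\cup\sigma')}{\mu(c[t_0-s,t_0])}.
\]
For a fixed vector $\dot c(t_0)$, this is the conditional law of $F(\eps)$ given the segment $c[t_0-s,t_0]$. So it converges almost surely to a law $p_\infty$, which depends only on the backward ray.

\begin{prop}\label{ray}
For almost every $F$, every door $\eps$ of $F$, and almost every line of $F$ through $\eps$, we have $p_\infty=q_F^\eps$.
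\end{prop}

\begin{proof}
For a $\Gamma$-invariant function $G$ of a crossing, let $\langle G\rangle$ be the expected sum of $G$ over the crossings in the time interval $[0,1]$. This is a finite sum over the orbits of doors. Each term is an integral against the product of $\mu$ and a smooth positive measure on the unit vectors leaving $\sigma$ through $e$. Put $i_s=-\log p_s(F(\eps))$. The backward ray is a function of $F^\eps$. Hence $\langle i_s\rangle$ decreases to $\langle i_\infty\rangle\geq\langle i\rangle$, and equality holds only if $p_\infty=q_F^\eps$ almost everywhere.

Let $t_1<t_2<\cdots$ be the positive crossing times, and put
\[
J_t=-\log\frac{\mu(c[0,t])}{\mu(c(0))}=\sum_{t_j<t}i_{t_j},\qquad I_t=\sum_{t_j<t}i,
\]
where the $j$-th terms are evaluated at the $j$-th crossing. Then $\EE J_t=\int_0^t\langle i_s\rangle\,ds$ and $\EE I_t=t\langle i\rangle$. So it suffices to prove that
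\begin{equation}\label{upper}
\EE J_t\leq\EE I_t+o(t).
\end{equation}

Condition on the vector $\dot c(0)$, based in a tile $\sigma_0$, and use a chart in which $c(s)=sv$. The conditional expectation of $J_t$ is the entropy of the random segment $c[0,t]$. This segment is determined by the tile containing $c(t)$. We bound its entropy by revealing $F$ in stages. Fix a small $\delta>0$ and a large $R$, and let $t$ be large. The constants $C$ depend only on $X$ and $\mu$.

\smallskip\noindent
\emph{The beginning.} Reveal the tiles that meet $B(0,\delta t)$. By convexity, they are determined by $n+1$ tiles containing the vertices of a simplex around this ball. Balls of $X$ grow at most exponentially, so this costs entropy at most $C\delta t$.

\smallskip\noindent
\emph{The middle.} At each stage let $D$ be the intersection of all flats that contain the tiles revealed so far. It is a convex union of tiles, and it contains $B(0,\delta t)$. Suppose that $d(tv,D)>\delta t$.

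Consider the rays from $tv$ through the points of $B(0,\delta t)$. They enter $D$ inside $B(0,t)$, at distance more than $\delta t$ from $tv$. Their entry points therefore form a set of $(n-1)$-volume at least $C^{-1}(\delta^2t)^{n-1}$. This set lies in the sides of $D$ whose hyperplanes separate $0$ from $tv$. By Lemma \ref{flats}(2), one of these sides contains an $(n-1)$-ball of radius $2\kappa t$ inside $B(0,t)$, where $\kappa=\kappa(\delta)>0$. Choose such a ball by a fixed rule, and let $\beta$ be the concentric ball of radius $\kappa t$.

Using auxiliary randomness, pick a uniform point of $\beta$. It lies in a door $\eps$ leading out of $D$, and we reveal $F(\eps)$. The set $D$ contains the convex hull of the larger $(n-1)$-ball and of $B(0,\delta t)$. For large $t$ it therefore contains the half-ball of radius $R$ at $\eps$, so $q_{F,R}^\eps$ is known at this stage. Repeat this until $d(tv,D)\leq\delta t$. The process stops, since each stage reveals a new tile meeting $B(0,t)$. Its total entropy is at most the expected sum of $-\log q_{F,R}^\eps(F(\eps))$ over the doors used. Each term is at most $i+g_R(F,\eps)$, where
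\[
g_R(F,\eps)=\bigl|\log q_{F,R}^\eps(F(\eps))-\log q_F^\eps(F(\eps))\bigr|.
\]

Once a hyperplane has been used, $D$ has points on both sides of it. So no hyperplane is used twice. All of them are crossed by $c[0,t]$ in the direction of the normal, and $i$ is constant along a wall. Hence the terms $i$ add up to at most $I_t$. The successive balls $\beta$ lie in distinct hyperplanes. So the terms $g_R$, averaged over the auxiliary choices, add up to at most
\[
C(\kappa t)^{1-n}\sum_\eps g_R(F,\eps),
\]
where the sum is over all doors of $F$ meeting $B(0,t)$. Now average over $\dot c(0)$ as well. The set of base points in $F$ within distance $t$ of a given facet has volume at most $Ct^n$. So this last sum has expectation at most $Ct^n\bar g_R$, where $\bar g_R=\max_\eps\int g_R(F,\eps)\,d\mu(F)$. By Lemma \ref{laws}(1), $\bar g_R\to0$ as $R\to\infty$.

\smallskip\noindent
\emph{The end.} The tile containing $c(t)$ is now within distance $\delta t$ of a known tile. Revealing it costs at most $C\delta t$.

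\smallskip
Altogether $\EE J_t\leq\EE I_t+C\kappa^{1-n}\bar g_Rt+C\delta t$. Letting $t\to\infty$, then $R\to\infty$, then $\delta\to0$, we get \eqref{upper}.
\end{proof}

\begin{prop}\label{balance}
For almost every $F$ we have $\sum_{\gamma\in\Phi}s_\gamma\gamma=0$.
\end{prop}

\begin{proof}
By Proposition \ref{ray}, $i_s\to i$ in $L^1$, so $\EE|J_t-I_t|=o(t)$. Given $\dot c(0)$ and the whole line up to a crossing, the next tile has law $p_\infty=q_F^\eps$. So the differences $i-\eta$ at successive crossings are martingale increments, with bounded conditional variances. They vanish except at walls, and $c[0,t]$ crosses $O(t)$ walls. Hence $\EE|I_t-\sum_{t_j<t}\eta|=o(t)$. Together with \eqref{density}, this gives
\[
J_t/t\longrightarrow\sum_{\gamma\in\Phi}s_\gamma\max(\gamma\cdot v,0)\quad\text{in }L^1,
\]
where $v$ is the direction of $c$. The map $(F,c)\mapsto(F,c(t-\cdot))$ preserves the measure, changes $J_t$ by a bounded amount, and replaces $v$ by $-v$. So the limit is the same for $v$ and $-v$. Thus $\sum s_\gamma\,\gamma\cdot v=0$ for almost every $v$.
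\end{proof}

\noindent
Let $\cG$ be a conull set of flats on which Lemma \ref{laws} and Proposition \ref{ray} hold. We call its elements \emph{typical}. Since $p_\infty$ depends only on the ray, we have:
\begin{itemize}
\item[(T1)] If $F,F'\in\cG$ have a common door $\eps=(\sigma,e)$, and $F\cap F'$ contains a non-empty open set of rays that start on $e$ and enter $\sigma$, then $q_F^\eps=q_{F'}^\eps$.
\end{itemize}
For almost every $F$ and every door $\eps$ of $F$, the set $\cG$ is conull for the conditional measure given $F^\eps$. Discard the flats for which this fails, and repeat this countably many times. We may then also assume:
\begin{itemize}
\item[(T2)] If $F\in\cG$ and $\sigma'\in\operatorname{supp}q_F^\eps$, then some $F'\in\cG$ contains $F^\eps\cup\sigma'$.
\end{itemize}
In the same way, any conull subset of $\cG$ contains a conull set with both properties.

\section{Proof of the main result}\label{s:proof}

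We prove Theorem \ref{rigidity}. Fix $F_0\in\cG$ and a chart on it. The flats that share a tile with $F_0$ have altogether countably many directions of facets in this chart. Call $v$ \emph{generic} if it is parallel to none of them. For generic $v$, let $\cL$ be the set of typical flats that share with $F_0$ a translate of an open cone around $-v$. Then $Y=\bigcup_{F\in\cL}F$ is a connected subcomplex.

Any two flats of $\cL$ share such a cone, so their charts fit together to give a map $\rho:Y\to\RR^n$. If they share a point, then by convexity they share all rays from this point with direction close to $-v$. A door or a normal $\gamma$ is \emph{forward} if $\gamma\cdot v>0$.

\step{Step 1: the links of the ridges of $Y$.}
Let $e$ be a facet of $Y$. All flats of $\cL$ through $e$ contain the same tile $\sigma$ on the side of $-v$. By (T1), they have the same branching law at the forward door $\eps=(\sigma,e)$, and we denote it by $q^e$. The flat $F'$ given by (T2) belongs to $\cL$. So the tiles of $Y$ containing $e$ are exactly $\sigma$ and the elements of $\operatorname{supp}q^e$.

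Let $z$ be a ridge of $Y$, let $G$ be its link in $Y$, and let $\Pi$ be the plane orthogonal to $\rho(z)$. Let $w$ be the direction of the projection of $-v$ to $\Pi$. Each $F\in\cL$ containing $z$ gives a \emph{circle} of length $2\pi$ in $G$, which $\rho$ maps isometrically onto the unit circle of $\Pi$. The graph $G$ is the union of these circles, and they all contain the same edge above $w$.

A circle consists of two \emph{arcs} from $w$ to $-w$, a left one and a right one. Along either arc we cross only forward doors. Either arc determines the circle: together with the edges above $w$ and $-w$ it has length more than $\pi$, so the rest of the circle is an immersed path of length less than $\pi$. For a forward unit vector $\gamma\in\Pi$, the hyperplane through $z$ with normal $\gamma$ meets each arc once.

\begin{lem}\label{pattern}
The degree $d(\gamma)$ and the entropy $\eta(\gamma)$ of this hyperplane are the same in all flats of $\cL$ containing $z$.
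\end{lem}

\begin{proof}
Suppose first that two such flats share the half-space behind a forward door at $z$, with normal $\nu$. For $\gamma=\nu$ they have the same law at this door. For $\gamma\neq\nu$, the hyperplane meets the open half-circle that they share. At that point, either neither flat has a facet, or both have the same forward door and hence the same law. In both cases the claim follows from Lemma \ref{laws}.

Now take any two flats of $\cL$ containing $z$. At the first door where their left arcs differ, use (T2) to modify the first flat so that it follows the second. After finitely many such moves the left arcs agree. Then the circles agree, and so do the laws at all their forward doors.
\end{proof}

\noindent
Choose the left arc at random, one tile after another, using the laws $q^e$. By (T2), this defines a probability measure on the set of all circles. By Lemma \ref{laws}(3), the probability of the tile actually chosen is the same at the two doors of a wall. So choosing the right arc at random gives the same measure.

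\step{Step 2: an inequality at each ridge.}
Let $F$ be a typical flat and $z$ a ridge of $F$. Suppose that $z$ lies in a branching wall with normal $\nu$, and let $u\in\Pi$ be a unit vector orthogonal to $\nu$. For $0<\theta<\pi$, let $d_\theta$ and $\eta_\theta$ be the degree and the entropy of the hyperplane through $z$ with normal
\[
\gamma_\theta=\cos\theta\;\nu+\sin\theta\;u .
\]

\begin{lem}\label{local}
We have $\Delta:=\sum_\theta\eta_\theta\cot\theta\geq0$. If $\Delta=0$, then $d_\theta=d_{\pi-\theta}$ for all $\theta$.
\end{lem}

\begin{proof}
Apply Step 1 with $F_0=F$. Choose a generic $v$ such that $w$ lies in the edge of the circle of $F$ that ends at $x=-u$ and lies on the side of $-\nu$. Then $\nu$ is forward, and so are all the branching normals $\gamma_\theta$.

Say that the left arc is the one through $x$. It first crosses the wall at $x$, entering a tile $b$. It then meets the hyperplane with normal $\gamma_\theta$ at angle $\theta$ from $x$. The right arc crosses the same branching walls in the opposite order, and finally crosses the wall with normal $\nu$ at a point $\bar x$ above $u$. Let $A$ be the part of the right arc from $w$ to $\bar x$. By Lemma \ref{pattern} and the chain rule,
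\[
H(A)=\sum_\theta\eta_\theta,\qquad\#\operatorname{supp}A=\prod_\theta d_\theta .
\]

Given $A$, the circle is determined by the choice made at $\bar x$. By Lemma \ref{laws}(3), this choice is equivalent to the choice of $b$, and the conditional law of $b$ is the branching law at $x$. So $A$ and $b$ are independent, and the circles correspond bijectively to the pairs $(A,b)$ in the product of the two supports. Let $B_b(A)$ be the half of the circle $(A,b)$ that runs from $x$ through $b$ to $\bar x$. It contains the left arc beyond $x$, so it determines $A$. For fixed $b$, independence shows that it is distributed as in the random construction of the left arc.

Since the wall is branching, we can fix two different values $b$ and $b'$. For $0<\phi<\pi$, let $U$ record the choices made by $B_b(A)$ at angles $\theta\leq\phi$. Let $V$ record the choices made by $B_{b'}(A)$ at angles $\theta<\pi-\phi$. Both are functions of $A$.

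We claim that $(U,V)$ determines $A$. Indeed, $U$ determines the point $y$ of $B_b(A)$ at an angle slightly larger than $\phi$, and $V$ determines the point $y'$ of $B_{b'}(A)$ at angle $\pi-\phi$. The two halves leave $x$ along different edges. They must also reach $\bar x$ along different edges, because there is no cycle shorter than $2\pi$. So the path from $y$ to $y'$ through $\bar x$ is immersed and has length less than $\pi$. It is therefore determined by $y$ and $y'$. This gives $B_b(A)$, and hence $A$.

It follows that $H(A)\leq H(U)+H(V)$, which reads
\begin{equation}\label{domination}
N(\phi):=\sum_{\theta\leq\phi}\eta_\theta-\sum_{\theta\geq\pi-\phi}\eta_\theta\;\geq\;0 .
\end{equation}
The function $N$ is right-continuous and vanishes near $0$ and $\pi$. Integration by parts gives
\[
2\Delta=\int_0^\pi\frac{N(\phi)}{\sin^2\phi}\,d\phi\geq0 .
\]
If $\Delta=0$, then $N=0$, so $U$ and $V$ are independent for every $\phi$. In that case $\#\operatorname{supp}A=\#\operatorname{supp}U\cdot\#\operatorname{supp}V$, that is,
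\[
\prod_{\theta\geq\pi-\phi}d_\theta=\prod_{\theta\leq\phi}d_\theta\qquad\text{for all }\phi.
\]
Hence $d_\theta=d_{\pi-\theta}$.
\end{proof}

\step{Step 3: the inequality is an equality.}
Work in an ergodic component of the space of parametrized flats, and let $\nu\in\Phi$. Every $\gamma\in\Phi\setminus\{\pm\nu\}$ can be written uniquely as $\cos\theta\,\nu+\sin\theta\,u$, with $u$ a unit vector orthogonal to $\nu$ and $0<\theta<\pi$. Let $\Phi_u$ be the set of those $\gamma$ that correspond to a given $u$.

Let $W$ be a branching wall with normal $\nu$. The walls with normal in $\Phi_u$ cut $W$ along parallel subspaces of codimension $2$, which are unions of ridges. To each of these subspaces Lemma \ref{local} attaches a number $\Delta\geq0$. Add these numbers along a segment of $W$ of length $t$ and direction $u$. By \eqref{density}, the walls with normal $\gamma$ contribute $s_\gamma t\sin\theta\cot\theta+o(t)$. So the average of $\Delta$ along $W$ is
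\[
\bar\Delta_u=\sum_{\gamma\in\Phi_u}s_\gamma\,\gamma\cdot\nu\;\geq\;0 .
\]
By Proposition \ref{balance},
\[
\sum_u\bar\Delta_u=s_{-\nu}-s_\nu .
\]
Thus $s_{-\nu}\geq s_\nu>0$. In particular $-\nu\in\Phi$, and the same argument for $-\nu$ gives $s_{-\nu}=s_\nu$. So $\bar\Delta_u=0$ for all $u$.

Consider the sum of the numbers $\Delta$ attached to the subspaces that meet the unit square spanned by $u$ and $\nu$. It is a bounded non-negative function of the parametrized flat. We have just seen that its Birkhoff averages in direction $u$ tend to zero, so it vanishes almost everywhere. By translation invariance, almost surely all the numbers $\Delta$ vanish.

Let $r_\nu$ be the reflection with normal $\nu$. It sends $\gamma_\theta$ to $\gamma_{\pi-\theta}$. After shrinking $\cG$, Lemma \ref{local} gives the following at every ridge of every typical flat, for all unit vectors $\nu,\gamma\in\Pi$, forward or not:
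\begin{equation}\label{reflection}
d(\nu)\geq2\ \text{ and }\ \gamma\neq\pm\nu\quad\Longrightarrow\quad d(r_\nu\gamma)=d(\gamma).
\end{equation}
From now on, $\cL$ and $Y$ are defined using this smaller set $\cG$.

\step{Step 4: the links of the ridges have diameter $\pi$.}
Let $z$ be a ridge of $Y$, and fix $F\in\cL$ containing it. We claim that there are $m\geq1$ equally spaced lines in $\Pi$, and integers $a,b\geq1$ with $a=b$ if $m$ is odd, with the following property. The degree $d(\gamma)$ of a forward normal is $1$ unless $\gamma$ is orthogonal to one of these lines, and on these lines the degrees alternate between $a$ and $b$.

Let $\Psi=\{\gamma\in\Pi:d(\gamma)\geq2\}$, computed in $F$. If $\Psi$ lies in the union of two orthogonal lines, the claim holds with $m\leq2$. Otherwise, for every $\nu\in\Psi$ there is $\gamma\in\Psi$ that is neither parallel nor orthogonal to $\nu$. Then $\gamma'=r_\nu\gamma$ belongs to $\Psi$, and $r_{\gamma'}r_\nu r_\gamma\nu=-\nu$. In this product, no reflection is applied to a multiple of its own normal. So $d(-\nu)=d(\nu)$ by \eqref{reflection}. It follows that $d$ is invariant under the group generated by the $r_\nu$, $\nu\in\Psi$. This is a finite dihedral group, and $\Psi$ is the set of normals to its mirrors. The claim follows.

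Regard $G$ as a graph whose vertices are the points above these $m$ lines. Its edges have length $\pi/m$, and it has no cycle with fewer than $2m$ edges. By Step 1, the valences alternate between $a+1$ and $b+1$. We now use the standard count for generalized polygons.

Given an edge $E$ and one of its ends, consider the immersed paths that begin with $E$ and continue by $j$ further edges. We allow $0\leq j<m$ at either end of $E$, and $j=m$ at the chosen end. By the bound on cycles, these paths have distinct last edges. Their number depends only on $a$, $b$ and $m$. If $E$ is the edge above $w$, they reach every edge of $G$, because $G$ is a union of circles through $E$. So their number is the number of edges of $G$, and they reach every edge for every choice of $E$ and of its end.

Two edges of $G$ therefore lie either on a common path of at most $m$ edges, or on a common cycle of $2m$ edges. Hence $G$ has diameter $\pi$.

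\step{Step 5: $Y$ is a convex building.}
Let $L$ be the link in $Y$ of a cell $\tau$, with $j=\dim L\geq1$. It is a union of round $j$-spheres that all contain the direction of $-v$. So it is connected, and each of its $(j-1)$-cells lies in at least two $j$-cells. We show by induction on $j$ that $L$ has diameter $\pi$ and embeds isometrically in the link of $\tau$ in $X$.

For $j=1$, the diameter is $\pi$ by Step 4. A shortest path of $L$ is then an immersed path of length at most $\pi$, so it is a geodesic in the link in $X$.

Let $j\geq2$. By induction, $L$ is locally convex in the CAT(1) link of $\tau$ in $X$. So $L$ is compact, locally CAT(1), and has no closed geodesic shorter than $2\pi$. Hence it is CAT(1) \cite[II.4.16]{BH}. By Theorem \ref{CL} it is a spherical building, so it has diameter $\pi$. Its geodesics are local geodesics of length at most $\pi$ in the link in $X$, and therefore geodesics. This completes the induction.

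Thus $Y$ is closed, connected and locally convex in $X$, so it is convex. By Theorem \ref{CL}, it is a Euclidean building. This proves Theorem \ref{rigidity}.\qed

\section{From products of trees to buildings}\label{s:trees}

We prove Theorem \ref{main}. Clearly (2) implies (1). Assume (3). By \cite[Theorem 1.1]{BN}, an irreducible factor of $B$ of dimension $l\geq2$ contains a bi-Lipschitz copy of $T_3^l$. Each tree factor contains a bi-Lipschitz copy of $T_3$. So $X$ contains a bi-Lipschitz copy of $T_3^j\times\RR^{n-j}$, and (2) follows.

Now assume (1). View $Z=T_3^k\times\RR^{n-k}$ as a cube complex, and fix an end $\xi$ of $T_3$. The group
\[
P=(\operatorname{Aut}(T_3)_\xi)^k\times\ZZ^{n-k}
\]
is amenable. Let $\cE$ be the set of products of $\RR^{n-k}$ with $k$ lines, each joining $\xi$ to an end in a fixed countable dense set. Busemann functions give coordinates $x_1,\dots,x_n$ on every $E\in\cE$, with $x_i\to-\infty$ towards $\xi$ for $i\leq k$. Fix $E_0\in\cE$. Every $E\in\cE$ is the image of $E_0$ under an element of $P$ that preserves the coordinates. A subgroup $\ZZ^n<P$ acts on $E_0$ by translations.

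We may assume that the given coarse embedding sends vertices to vertices. Let $\cC$ be the closure of its $(\Gamma\times P)$-orbit in the space of maps between the vertex sets. All elements of $\cC$ have the same control functions, and $\Gamma\backslash\cC$ is compact. So $\Gamma\backslash\cC$ carries a $P$-invariant probability measure. It lifts to a $(\Gamma\times P)$-invariant Radon measure on $\cC$. Spaces of embeddings are used in a similar way in \cite{Sh}. We extend each $f\in\cC$ to a uniformly Lipschitz map $Z\to X$ by geodesic coning.

\step{Step 1: a cycle for each flat of $Z$.}
We use support sets, following \cite{BKS,Hu}. For $E\in\cE$, the proper map $f|_E$ defines a class in the locally finite homology of $X$, in degree $n$ and with coefficients in $\ZZ/2$. Since $\dim X=n$, this class is represented by a unique cellular cycle. Let $S(f,E)$ be its support. It is the union of the tiles over which $f|_E$ has odd degree, so it lies in $f(E)$.

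Conversely, $f(E)$ lies in a uniform neighbourhood of $S(f,E)$. Indeed, $f|_E$ has a continuous coarse inverse, defined on a neighbourhood of $f(E)$ and with values in $E$. It sends the cycle to the fundamental class of $E$, so it maps $S(f,E)$ onto $E$.

The degree over a tile depends only on the part of $E$ that is mapped near this tile. Consequently, for $E,E'\in\cE$,
\begin{equation}\label{intersection}
d_{\mathrm{Haus}}\bigl(S(f,E)\cap S(f,E'),\,f(E\cap E')\bigr)\leq C,
\end{equation}
with $C$ independent of $E$ and $E'$.

Finally, $S=S(f,E)$ has the extension property of \cite{BKS,Hu}: every geodesic of $X$ that ends at a point $y\in S$ extends beyond $y$ by a ray in $S$. To see this, note that the link of $y$ in $S$ carries a non-zero cycle of top dimension in the CAT(1) link of $y$ in $X$. So it does not lie in an open ball of radius $\pi$, since such a ball is contractible. The geodesic therefore extends locally in $S$, and $S$ is closed.

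\step{Step 2: almost surely $S=S(f,E_0)$ is a flat.}
Identify $E_0$ with $\RR^n$. By Kingman's theorem and the Lipschitz bound, for almost every $f$ there is a seminorm such that
\begin{equation}\label{shape}
d(f(0),f(x))=\|x\|+o(|x|).
\end{equation}
This seminorm does not change when $f$ is translated by $\ZZ^n$. So for fixed $x$ and $y$,
\begin{equation}\label{pairs}
R^{-1}d(f(Rx),f(Ry))\longrightarrow\|x-y\|
\end{equation}
in probability. Along some fixed sequence $R\to\infty$, the convergence holds almost surely, and uniformly on bounded sets. From now on $R$ belongs to this sequence. The CAT(0) inequality for quadrilaterals passes to the limit and yields the parallelogram law. So $\|\cdot\|^2$ is a quadratic form.

Let $Q$ be a Euclidean ball or an ellipsoid centred at $0$, and put $S_R=S\setminus f(E_0\setminus RQ)$. We claim that
\begin{equation}\label{volume}
\limsup R^{-n}\vol(S_R)\leq\vol_{\|\cdot\|}(Q),
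\end{equation}
where the right side is zero if the form is degenerate.

Fix $\delta,\delta'>0$, and put $\|x\|_\delta^2=\|x\|^2+\delta|x|^2$. By \eqref{pairs}, for large $R$ the restriction of $f$ to a maximal $\delta'R$-separated subset of $RQ$ is $1$-Lipschitz for $\|\cdot\|_\delta$. By the Kirszbraun theorem for CAT(0) targets \cite{LS}, this restriction extends to a $1$-Lipschitz map $g:RQ\to X$. The distance between $f$ and $g$ is $O(\delta'R)$. So the geodesic homotopy between them on $\partial(RQ)$ has volume $O(\delta'R^n)$. The maps $f|_{RQ}$ and $g$ form a cycle together with this homotopy, and $X$ has no non-zero compact $n$-cycle. Hence almost every point of $S_R$ lies in the image of $g$ or of the homotopy. Letting $\delta'\to0$ and then $\delta\to0$ proves \eqref{volume}.

Since $f$ is a coarse embedding and $S$ is coarsely dense in $f(E_0)$, the volume of $S_R$ is at least a constant times $R^n$. So the form is non-degenerate. Now take for $Q$ its unit ball. By \eqref{shape} and \eqref{volume},
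\[
\liminf_{r\to\infty}r^{-n}\vol(S\cap B(f(0),r))\leq\omega_n,
\]
where $\omega_n$ is the volume of the Euclidean unit ball.

Let $p\in S$ and $0<t<1$. Geodesic contraction towards $p$ with ratio $t$ is $t$-Lipschitz. By the extension property, the image of $S\cap B(p,r)$ under it contains $S\cap B(p,tr)$. So $r^{-n}\vol(S\cap B(p,r))$ is non-decreasing in $r$, and its limit at infinity is at most $\omega_n$. If $p$ is interior to a tile, it equals $\omega_n$ for small $r$. By continuity,
\[
\vol(S\cap B(p,r))=\omega_nr^n\qquad\text{for all }p\in S\text{ and }r>0.
\]

Take $p$ interior to a tile of $S$. The map $\log_p:S\to\RR^n$ is $1$-Lipschitz. By the extension property it maps $S\cap B(p,r)$ onto $B(0,r)$, so it does not decrease the volume of any subset. Suppose that it decreases the distance between two points $y,y'\in S$. Then the disjoint open balls of radius $d(y,y')/2$ around them are mapped into overlapping Euclidean balls of the same radius, and volume is lost. So $\log_p$ is an isometry, and $S$ is a flat.

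\step{Step 3: the building.}
The group $\ZZ^n$ acts freely and properly on $\cC$, and $S(f,E_0)$ is invariant under this action. Push the measure on $\cC/\ZZ^n$ forward by $f\mapsto S(f,E_0)$. We obtain a $\Gamma$-invariant measure $\mu$ on $\cF$. It is a Radon measure: if $S(f,E_0)$ contains a given tile, then some translate of $f$ maps $0$ close to this tile. Let $\cG$ be given by Theorem \ref{rigidity}. By $P$-invariance, we can fix $f$ such that, for every $E\in\cE$, the set $F_E=S(f,E)$ is a flat in $\cG$ and $f|_E$ satisfies \eqref{shape} and \eqref{pairs}.

Let $E\in\cE$. Along a subsequence, the rescaled maps $x\mapsto R^{-1}f(Rx)$ converge to a linear isomorphism from $E$ to $F_E$. For $i\leq k$, let $\gamma_i(E)$ be the outer normal of the image of $\{x_i\leq0\}$. These $k$ vectors are linearly independent.

Suppose that $E'\in\cE$ meets $E$ in $\{x_i\leq l\}$. By \eqref{intersection}, the convex set $F_E\cap F_{E'}$ has as its recession cone the half-space with outer normal $\gamma_i(E)$. So it is itself a half-space with this normal. There is such an $E'$ for every $l\in\ZZ$. By \eqref{intersection} again, the boundaries of these half-spaces are uniformly coarsely dense in $F_E$.

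Put $F_0=F_{E_0}$ and $\gamma_i=\gamma_i(E_0)$. Choose a generic $v$ with $\gamma_i\cdot v>0$ for all $i\leq k$. Every $E\in\cE$ meets $E_0$ in a set that contains $\{x_1,\dots,x_k\leq l\}$ for some $l$. By \eqref{intersection}, $F_E\cap F_0$ contains a translate of an open cone around $-v$. So all the flats $F_E$ lie in the convex building $Y$ of Theorem \ref{rigidity}.

\step{Step 4: the factors of $Y$.}
Decompose $Y$ as in Theorem \ref{KL}. Its flats are products of apartments of the factors. So if two of them meet in a half-space, the normal is tangent to a single non-Euclidean factor. Thus each $\gamma_i$ is tangent to one factor. This factor is not a cone, because in a cone the boundaries of all such half-spaces pass through the apex. Since the $\gamma_i$ are independent, the factors that occur have total dimension $j\geq k$. Replace each of the other factors by one of its apartments.

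It remains to treat a tree factor $Y_1$ tangent to some $\gamma_i$. Consider the flats $E\in\cE$ that differ from $E_0$ only in the $i$-th coordinate. For such $E\neq E_0$, the intersection $F_E\cap F_0$ is a half-space with normal $\gamma_i$ in $F_0$ and with normal $\gamma_i(E)$ in $F_E$. So $\gamma_i(E)$ is tangent to $Y_1$. The projections of these flats $F_E$ to $Y_1$ are lines with a common end. By Step 3, the points of each line at which another of these lines branches off are uniformly coarsely dense. They are also uniformly separated, by Lemma \ref{flats}(1). So the union of these lines is a subtree without leaves whose edges, between consecutive branch points, have lengths between two positive constants. Replace $Y_1$ by this subtree.

The resulting convex subset of $X$ is isometric to $B\times\RR^{n-j}$, with $B$ a model building of dimension $j\geq k$. This proves Theorem \ref{main}.\qed

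\begin{rem}
The flats of $\cE$ cover $Z$, so the proof also locates the embedding. Given any coarse embedding $Z\to X$, some limit of its translates under $\Gamma\times\operatorname{Aut}(Z)$ has its image within bounded distance of a convex Euclidean building in $X$.
\end{rem}

\end{document}
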